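\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Diffractive trapping by polyhedra]{Logarithmic resonance-free regions for non-trapping polyhedra, with a converse in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

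\begin{document}

\begin{abstract}
We study the Dirichlet or Neumann Laplacian outside a polyhedral obstacle in $\RR^n$, $n\ge2$. The obstacle need not be convex, connected, or in general position. We prove that if its geometric rays escape, then there are no resonances in a region
\[
\Re\lambda\ge\lambda_0,\qquad \Im\lambda\ge-\nu_0\log\Re\lambda,
\]
and the cut-off resolvent is polynomially bounded there, however many diffracted rays are trapped. For $n=2$ we prove that the hypothesis is also necessary for this conclusion. In particular, the conclusion fails for a pair of triangles whose billiard trajectories all escape after at most two reflections.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $\cO\subset\RR^n$, $n\ge2$, be a finite union of compact convex polytopes with nonempty interior, and let $X$ be the closure of its complement. Let $\Delta\ge0$ be the Dirichlet or the Neumann Laplacian on the interior of $X$, and set
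\[
R(\lambda)=(\Delta-\lambda^2)^{-1},\qquad \Im\lambda>0.
\]
For $\chi\in C_c^\infty(\RR^n)$ the operator $\chi R(\lambda)\chi$ continues meromorphically across the positive real axis \cite[Chapter 4]{DZ}. Its poles are the resonances.

To state the dynamical hypothesis, write $\partial X$ as a finite union of \emph{facets}, that is, closed convex polyhedra of dimension $n-1$. For $a\in X$, let $E_a$ be the space of vectors parallel to all facets containing $a$. Near $a$ we have
\[
X=a+(E_a\oplus C_a),
\]
where $C_a\subset E_a^\perp$ is a polyhedral cone, in general not convex. We call $\dim E_a^\perp$ the \emph{codimension} of $a$. The same notions apply with the cone $C_a$ in place of $X$.

\begin{defi}\label{defi:rays}
A \emph{ray} of speed $\sigma>0$ is a path $\gamma$ in $X$, made of finitely many affine pieces of speed $\sigma$, whose velocities $\xi_\pm=\dot\gamma(t\pm0)$ satisfy
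\[
\xi_+-\xi_-\perp E_{\gamma(t)}
\]
at each interior time $t$. It has a \emph{collision} at $t$ if the components $\xi_\pm^\perp$ orthogonal to $E_{\gamma(t)}$ are nonzero.

Every collision of codimension one is called \emph{geometric}. A collision at a point $a$ of higher codimension is geometric if there is a geometric ray $\RR\to C_a\setminus\{0\}$ with initial velocity $\xi_-^\perp$ and final velocity $\xi_+^\perp$. A ray is geometric if all its collisions are.
\end{defi}

This is a definition by induction, since points of $C_a\setminus\{0\}$ have smaller codimension than $a$. Geometric rays reflect specularly at faces, and at an edge or vertex they imitate a ray that narrowly misses it. In the plane they are the geometric geodesics of \cite{MW,BW}.

We say that $\cO$ is \emph{non-trapping} if the geometric rays contained in any given ball have bounded length. Nothing is assumed about the other rays, which may for instance run back and forth along an edge forever.

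\begin{theorem}\label{theo:main}
Let $n\ge2$ and let $\cO$ be non-trapping. For each $\chi\in C_c^\infty(\RR^n)$ there exist $\nu_0,\lambda_0,C>0$ such that there are no resonances in
\begin{equation}\label{eq:region}
\Re\lambda\ge\lambda_0,\qquad -\nu_0\log\Re\lambda\le\Im\lambda\le0,
\end{equation}
and throughout this region
\begin{equation}\label{eq:bound}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C|\lambda|^{-1}e^{C|\Im\lambda|}.
\end{equation}
\end{theorem}

Star-shaped polyhedra are non-trapping. Indeed, by induction on codimension, the jump of the velocity at a geometric collision is a nonnegative combination of the normals to the adjacent facets that point into $X$. Hence $\gamma\cdot\dot\gamma$ increases at rate at least $\sigma^2$. A disconnected example is $[1,2]^n\cup[-2,-1]^n$. By the same induction, a cube reverses at most one component of the velocity of a geometric ray, whereas returning to the other cube requires reversing all of them.

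In the plane the hypothesis of Theorem \ref{theo:main} cannot be weakened.

\begin{theorem}\label{theo:converse}
Let $n=2$. Suppose that for each $\chi\in C_c^\infty(\RR^2)$ the operator $\chi R(\lambda)\chi$ is holomorphic and bounded by a power of $|\lambda|$ in some region \eqref{eq:region}. Then $\cO$ is non-trapping.
\end{theorem}

For example, let $\cO_1$ be the triangle with vertices $(0,0)$, $(0,1)$, $(-1,1/3)$, and let $\cO_2$ be its reflection through the point $(1/2,0)$. No three of the six vertices are collinear. A billiard trajectory that misses the vertices can pass from $\cO_1$ to $\cO_2$ only with $\xi_1>0>\xi_2$, and back only with $\xi_1<0<\xi_2$. On arrival it hits one of the sides with directions $(0,-1)$ and $(3,-1)$. Its component in that direction is positive and is conserved, so it cannot go back. By symmetry, every such trajectory has at most two reflections.

However, the segment from $(0,0)$ to $(1,0)$, traversed back and forth, is a geometric ray. So the conclusion of Theorem \ref{theo:main} fails for $\cO_1\cup\cO_2$.

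Our proof of Theorem \ref{theo:main} gives no explicit value of $\nu_0$. Theorem \ref{theo:converse} concerns the region together with a polynomial bound, and does not by itself locate resonances.

\subsection{Context and previous work}
Outside a smooth non-trapping obstacle every logarithmic region contains only finitely many resonances; see \cite{DZ}. Corners can produce resonances along logarithmic curves, as Burq showed \cite{Bu}.

Baskin--Wunsch \cite{BW} proved Theorem \ref{theo:main} for $n=2$ under the additional assumption that no three vertices are collinear, in response to a conjecture of Chandler-Wilde--Graham--Langdon--Spence \cite{CGLS}. Their proof rests on the theory of diffraction by isolated cone points \cite{CT,MW}. In that setting the optimal constant was found by Galkowski \cite{Ga} and Hillairet--Wunsch \cite{HW}.

We know of no published logarithmic region for polyhedra in dimension three or more. On the real axis, multiplier methods apply to star-shaped Dirichlet obstacles and some others \cite{CM,CSGS}. On manifolds with corners, Vasy \cite{Va} proved that singularities follow broken rays. Melrose--Vasy--Wunsch \cite{MVW} proved that the diffracted wave is smoother than the incident one if the latter does not focus on the corner. The difficulty for polyhedra is that diffractions occur in succession, near a vertex at arbitrarily small distances from one another, and that one edge can focus a wave onto another.

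Baskin and Wunsch point out that a geometric ray need not be a limit of billiard trajectories, and they leave open whether propagation along such rays can be ruled out \cite[Section 2.1]{BW}. Theorem \ref{theo:converse} and the example above show that it cannot.

Our starting point is the argument of Gannot--Wunsch \cite{GW} for conormal potentials. They view a resonant state at logarithmic depth $\nu$ as a solution of the time-dependent Schr\"odinger equation of size $h^{\nu t}$. They compare this with the fixed power of $h$ that a trapped wave loses by diffraction within a bounded time. For polyhedra this loss is absent in general, because of focusing. We recover it in two steps.
\begin{enumerate}
\item A wave that is localized in balls of radius $\ep$, at the beginning and end of a long enough time interval, does lose a fixed power $\ep^\alpha$. This is proved by induction on codimension.
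\item Over $N$ such intervals only $O(\ep^{-2n})$ sequences of balls contribute, with an exponent independent of $N$. The reason is that a ray is determined by its endpoints up to finitely many choices.
\end{enumerate}
For large $N$ the loss $\ep^{N\alpha}$ outweighs the count.

Several ingredients are borrowed. Summing over sequences of cutoffs is familiar from hyperbolic trapping \cite{NZ}. Lemma \ref{lem:rays} is a variant of Sinai's bound on collisions in a polyhedral angle \cite{Si}, and the uniqueness in Lemma \ref{lem:unique} is known for linear point billiards \cite{FKM}. The iterated Fresnel integrals of Section \ref{sec:plane}, and the rotation of their contours, occur in the theory of knife-edge diffraction \cite{Vo}; see \cite{FHH} for a microlocal treatment of two successive geometric diffractions.

\section{Resonances}

Until Section \ref{sub:widths}, $X$ denotes any finite union of closed convex polyhedra with nonempty interior, in a Euclidean space of dimension at least two. This includes the cones $C_a$ of dimension at least two.

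\subsection{Rays}
Definition \ref{defi:rays} makes sense over any real closed field $\FF$ containing the coefficients of the inequalities that define $X$. Both lemmas of this subsection hold over such a field. We use the Tarski--Seidenberg principle \cite{BCR} without further comment.

Given $\sigma>0$, a map $x:[0,T]\to X$ and an interval $J=[t_1,t_2]$, define the ellipsoid
\[
\cE_J=\{w:\ |w-x(t_1)|+|w-x(t_2)|\le\sigma(t_2-t_1)\}.
\]
Consider the following conditions.
\begin{itemize}
\item[(L)] $|x(t)-x(s)|\le\sigma|t-s|$ for all $s,t$.
\item[(Q)] If $a$ lies in the hyperplane of every facet that meets $\cE_J$, then $|x(t)-a|^2-\sigma^2t^2$ is affine on $J$.
\end{itemize}
Under (L), the inclusion $J'\subset J$ implies $\cE_{J'}\subset\cE_J$.

\begin{lemma}\label{lem:rays}
Suppose that $\sigma T\le L$ for an integer $L$, or that $X$ is a cone. An arbitrary map $x:[0,T]\to X$ is a ray of speed $\sigma$ if and only if it satisfies \textup{(L)} and \textup{(Q)}. The number of its collisions is then bounded in terms of $X$ and $L$, and for a cone in terms of $X$ alone.
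\end{lemma}

\begin{proof}
A ray satisfies (L). In the situation of (Q) we have $x(t)-a\in E_{x(t)}$ on $J$. Hence $(x-a)\cdot\dot x$ has no jumps, and (Q) follows.

Conversely, assume (L) and (Q). Let $\cH$ be a set of facet hyperplanes with nonempty intersection $A$. Let $J$ be an interval such that each facet meeting $\cE_J$ lies in a hyperplane from $\cH$. We show by induction on $\#\cH$ that $x|_J$ has a bounded number of affine pieces.

Choose orthogonal coordinates $(z,y)$ with $A=\{y=0\}$. Comparing (Q) for different $a\in A$ shows that $z(t)$ is affine, which settles the case $\cH=\emptyset$. Put $\rho^2=\sigma^2-|\dot z|^2$. By (L), $y(t)$ is $\rho$-Lipschitz, so we may assume $\rho>0$. By (Q),
\[
|y(t)|^2=d^2+\rho^2(t-t_*)^2,
\]
where the constant term is nonnegative because $|y|$ is $\rho$-Lipschitz. If $d=0$, equality holds in the triangle inequality, and $y$ is affine on each side of $t_*$.

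If $d>0$, consider the planar line $w(t)=(d,\rho(t-t_*))$. Let $J'=[t_1,t_2]\subset J$, and let $\theta<\pi$ be the angle between $w(t_1)$ and $w(t_2)$. For $(z',y')\in\cE_{J'}$, Minkowski's inequality gives
\[
|y'-y(t_1)|+|y'-y(t_2)|\le\rho(t_2-t_1)=|w(t_2)-w(t_1)|.
\]
Lay the triangles $0,y(t_1),y'$ and $0,y',y(t_2)$ side by side in a plane, and recall that $|y(t_i)|=|w(t_i)|$. We find that $y'\neq0$ and that $y'$ makes an angle at most $\theta$ with $y(t_1)$. There is $\theta_0>0$ such that no cap of radius $\theta_0$ in the sphere $|y|=1$ meets all hyperplanes of $\cH$. Divide $J$ into a bounded number of intervals with $\theta\le\theta_0$. The induction hypothesis applies to each.

There is $\ell>0$ such that facet hyperplanes meeting a common ball of radius $\ell$ have a common point; for a cone all of them do. Thus $x$ has a bounded number of affine pieces on $[0,T]$. Applying (Q) on a short interval around $t$, with $a\in x(t)+E_{x(t)}$, shows that $x$ is a ray of speed $\sigma$. Finally, there are finitely many affine spaces $a+E_a$, and each affine piece has at most one collision with each.
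\end{proof}

Conditions (L) and (Q) pass to uniform limits. Hence, for fixed $T$ and $N$, the set
\begin{equation}\label{eq:R}
\cR=\{(\sigma,t_0,\dots,t_N,\gamma(t_0),\dots,\gamma(t_N))\},
\end{equation}
where $t_k\in[0,T]$ and $\gamma$ is a ray on $[0,T]$ of speed $\sigma\in[1/4,4]$, is closed. It is semialgebraic by the bound on collisions. The same bound shows that being geometric is a semialgebraic condition on rays of bounded length.

The \emph{itinerary} of a ray is the sequence of affine spaces $a+E_a$ at its collisions.

\begin{lemma}\label{lem:unique}
Let $\gamma,\gamma':[0,T]\to X$ be rays with the same itinerary.
\begin{enumerate}
\item[(a)] If they have the same endpoints, they coincide.
\item[(b)] If they have the same initial and the same final velocities, then $|\gamma(0)-\gamma'(0)|=|\gamma(T)-\gamma'(T)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_0,a_{k+1}$ be the endpoints of $\gamma$ and $a_1,\dots,a_k$ its collision points. Write $a_{i+1}-a_i=\ell_i\omega_i$ with $\ell_i>0$ and $|\omega_i|=1$. Use primes for $\gamma'$, and put $d_i=a_i-a_i'$. For $1\le i\le k$ the vector $d_i$ is orthogonal to $\omega_i-\omega_{i-1}$ and to $\omega_i'-\omega_{i-1}'$. Summation by parts gives
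\[
\sum_{i=0}^k(\ell_i+\ell_i')(1-\omega_i\cdot\omega_i')
=d_{k+1}\cdot(\omega_k-\omega_k')-d_0\cdot(\omega_0-\omega_0').
\]
In both cases the right side vanishes, so $\omega_i=\omega_i'$ for all $i$. Since $\omega_{i-1}\notin E_{a_i}$, part (a) follows by induction on $i$.

For (b), let $\tau_i,\tau_i'$ be the collision times. The affine maps describing $\gamma$ and $\gamma'$ after the $i$th collision differ by the constant $d_i-\sigma(\tau_i-\tau_i')\omega_i$. Before it they differ by $d_i-\sigma(\tau_i-\tau_i')\omega_{i-1}$, which has the same length.
\end{proof}

\subsection{The time-dependent Schr\"odinger equation}
Set
\[
\Lambda=h\sqrt\Delta,\qquad P=\Lambda^2,\qquad U(t)=e^{-itP/2h}.
\]
Functions of $\Lambda$ are extended evenly, and all spatial cutoffs are real. Fix $\psi\in C_c^\infty((1/4,4);[0,1])$ with $\psi=1$ on $[1/3,3]$.

\begin{lemma}\label{lem:speed}
Let $h\le\eta^3\le1$, and let $\sigma$ and $t$ be bounded. Let $f$ be even and supported in $[-\sigma,\sigma]$, with $|f^{(k)}|\le C_k\eta^{-k}$. Let $A,B$ be closed sets.
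\begin{enumerate}
\item[(a)] $\|[f(\Lambda),\chi]\|\le Ch\eta^{-3}\Lip\chi$ for bounded $\chi$.
\item[(b)] If $\dist(A,B)>\sigma|t|+\eta$, then $\one_BU(t)f(\Lambda)\one_A=O(h^\infty)$.
\item[(c)] For compact $A,B$, this operator changes by $O(h^\infty)$ if $X$ is modified outside a neighborhood of
\[
A\cup B\cup\{w:\dist(w,A)+\dist(w,B)\le\sigma|t|+\eta\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\cos(s\sqrt\Delta)$ moves supports by at most $|s|$. So the bounded function $\tau\mapsto e^{i\tau\chi}\cos(s\sqrt\Delta)e^{-i\tau\chi}$ has frequencies at most $|s|\Lip\chi$. Bernstein's inequality gives $\|[\cos(s\sqrt\Delta),\chi]\|\le|s|\Lip\chi$, and (a) follows by Fourier inversion.

By nonstationary phase,
\[
U(t)f(\Lambda)=\int_{|s|\le\sigma|t|+\eta}k(s)\cos(s\sqrt\Delta)\,ds+O(h^\infty),
\]
with $k$ independent of $X$. This gives (b).

For (c), take a wave on $X$ with data in $A$ at time $0$, and a wave on the modified set with data in $B$ at time $s$. At intermediate times their supports meet only where the two sets agree. Their Wronskian is therefore constant, so $\one_B\cos(s\sqrt\Delta)\one_A$ is unchanged.
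\end{proof}

Now let $C\subset\RR^m$, $m\ge2$, be a polyhedral cone with vertex $0$ and link $Y=C\cap\mathbb S^{m-1}$. The Laplacian $\Delta_Y$ has discrete spectrum, since $Y$ is a finite union of spherical simplices. Lemma \ref{lem:speed}(a) holds on $Y$ with the same proof.

Put $\nu=(\Delta_Y+(m-2)^2/4)^{1/2}$. Let $\cF$ be the unitary Hankel transform, which acts on each eigenspace of $\nu$ by the kernel
\[
(ih)^{-1}e^{-i\pi\nu/2}(rr')^{1-m/2}J_\nu(rr'/h).
\]
Separation of variables \cite{CT} and Weber's second exponential integral give, with $M=e^{i|x|^2/2h}$,
\begin{equation}\label{eq:hankel}
\begin{gathered}
\cF^2=S:=-e^{-i\pi\nu},\qquad U(1)=M\cF M,\\
\cF^*g(|x|)\cF=\cF g(|x|)\cF^*=g(\Lambda).
\end{gathered}
\end{equation}
Replacing $h$ by $th$ gives the corresponding formula for $U(t)$. Write $\chi[t]=U(-t)\chi U(t)$. Three consequences of \eqref{eq:hankel} are
\begin{gather}
\|xU(t)u\|=\|(x+thD)u\|,\label{eq:virial}\\
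U(1)g(|x|)U(1)=MS\,U(-2)g(\Lambda)M,\label{eq:tip}\\
\cF^*\chi[-\tau]\cF=(\chi(\tau\,\cdot))[1/\tau],\qquad\tau>0.\label{eq:lens}
\end{gather}
In \eqref{eq:virial}, $u$ is in the form domain and $|x|u\in L^2$. For \eqref{eq:lens}, note that $U(-\tau)\cF=\cF M^\tau$, which differs from $U(1/\tau)$ by a dilation and a unimodular multiplier.

We shall work with products of the form
\begin{equation}\label{eq:W}
W=\chi_NU(t_N-t_{N-1})\chi_{N-1}\cdots\chi_1U(t_1-t_0)\chi_0.
\end{equation}
The following propagation theorem is proved in Appendix \ref{app}. It remains true when $\kappa$ is decreased.

\begin{theorem}\label{theo:propagation}
Given $X$, $T$ and $N$, there exist $\kappa,h_0>0$ with the following property. Let $h<h_0$, let $0=t_0<\dots<t_N=T$, and let $I\subset[1/4,4]$ be a closed interval. Suppose that
\[
|\chi_k|\le1,\qquad \Lip\chi_k\le h^{-\kappa},\qquad \supp\chi_0\subset B(0,h^{-\kappa}).
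\]
If $\|W\one_I(\Lambda)\|\ge h^{1/2}$, then there is a ray $\gamma$ on $[0,T]$, of speed $\sigma\in[1/4,4]$, such that
\begin{equation}\label{eq:near}
\dist(\sigma,I)\le h^\kappa,\qquad \dist(\gamma(t_k),\supp\chi_k)\le h^\kappa\quad(0\le k\le N).
\end{equation}
\end{theorem}

\subsection{Decomposition along rays}\label{sub:K}
Our estimates must be uniform when a ray nearly grazes an edge or nearly meets a vertex. To obtain this we argue by contradiction and compute modulo powers of a small parameter.

Fix a sequence $\ep=\ep_j\to0$ and a nonprincipal ultrafilter on the indices $j$. Quantities may depend on $j$, and relations between them are required to hold on a set in the ultrafilter. A number $a$ is \emph{moderate} if $|a|\le\ep^{-c}$ for every constant $c>0$. It is \emph{negligible} if $|a|\le\ep^c$ for some constant $c>0$. An operator is negligible if its norm is. Thus $a$ is non-negligible exactly when $1/a$ is moderate.

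The moderate numbers form a convex subring of the ultrapower of $\RR$, and the negligible ones form its maximal ideal. The quotient $\KK$ is a real closed field containing $\RR$. A maximal subfield of the ring containing $\RR$ maps isomorphically onto $\KK$ \cite{DL}. This subfield is real closed, so it is preserved by semialgebraic functions. Since distance functions are Lipschitz, for closed semialgebraic $Z\subset\RR^d$ and moderate $x$ we obtain
\begin{equation}\label{eq:transfer}
\text{the class of $x$ lies in $Z(\KK)$}\iff\dist(x,Z)\text{ is negligible}.
\end{equation}
Applied to \eqref{eq:R}, this lets us pass between sequences of real rays and rays over $\KK$. We use the same letter for a sequence and its class.

\begin{lemma}\label{lem:split}
In the setting of Theorem \ref{theo:propagation}, with $\kappa$ small enough, let $h$ be negligible. Suppose that the $t_k$ are distinct in $\KK$, and that $\chi_k$ is supported in a ball of negligible radius about a moderate point $x_k$. Let $\Gamma$ be the set of rays over $\KK$ with $\gamma(t_k)=x_k$ and speed in $I$, and suppose that none has a collision at any $t_k$. Then $\Gamma$ is finite, and
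\[
W\one_I(\Lambda)=\sum_{\gamma\in\Gamma}W_\gamma\one_I(\Lambda)+O(h^{1/2}).
\]
Here $W_\gamma$ is a product as in Theorem \ref{theo:propagation} which contains, for each collision $a=\gamma(t)$, the consecutive factors
\begin{equation}\label{eq:factor}
\chi_+U(\tau)\chi_*U(\tau)\chi_-.
\end{equation}
The time $\tau$ is any sufficiently small positive element of $\KK$. The functions $\chi_\pm$ are supported negligibly close to $\gamma(t\pm\tau)$, and
\[
\chi_*(a+x'+x'')=\phi(|x'|/r)\phi(|x''|/r),\qquad x'\in E_a,\ x''\in E_a^\perp,
\]
with $r\ge h^\kappa$ negligible and $\phi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:rays} and \ref{lem:unique}(a), the number of rays in $\Gamma$ and of their collisions is bounded in terms of $X$ and $T$. Take $\tau$ less than a third of every gap between distinct times among the collision times and the $t_k$. Consider the finitely many times $s=t,t\pm\tau$, where $t$ is a collision time. For each $s$, choose representatives of the distinct points $\gamma(s)$, $\gamma\in\Gamma$, each lying exactly on the hyperplanes of the facets that contain its class.

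By \eqref{eq:transfer}, any sequence of real rays satisfying \eqref{eq:near} is negligibly close, at all these times, to a single $\gamma\in\Gamma$. Choosing a nearly worst ray for each $j$ shows that one negligible number $r/2\ge Ch^\kappa$ bounds all these distances.

At each time $s$ insert a partition of unity, consisting of a function of the form $\chi_*$ around each chosen point and one remainder. Expand the product. If $\kappa$ is small enough for the enlarged number of times, Theorem \ref{theo:propagation} bounds by $h^{1/2}$ every term except those that follow some $\gamma\in\Gamma$.
\end{proof}

\subsection{Diffraction by a cone}
The next proposition is the source of the loss at a non-geometric collision. It concerns the operator $S$ on $L^2(Y)$, and no Planck constant appears in its statement.

\begin{prop}\label{prop:cone}
Let $C\subset\RR^m$ be a polyhedral cone whose vertex has codimension $m\ge2$. Let $a_\pm$ be the indicator functions of caps of negligible radius about points $y_\pm\in Y$. If $a_+Sa_-$ is not negligible, then over $\KK$ there is a geometric ray $\KK\to C\setminus\{0\}$ with initial velocity $-y_-$ and final velocity $y_+$.
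\end{prop}

We first derive a consequence, which also serves in the inductive proof.

\begin{lemma}\label{lem:collision}
Suppose that Proposition \ref{prop:cone} holds in dimension $m$. If a ray $\gamma$ in Lemma \ref{lem:split} has a non-geometric collision of codimension $m$, then $W_\gamma\one_I(\Lambda)$ is negligible.
\end{lemma}

\begin{proof}
Let $a$ be the collision point. For small $\tau$, the sets $X$ and $a+(E_a\oplus C_a)$ agree in $B(a,20\tau)$. Using Lemma \ref{lem:speed}(a), insert a fixed cutoff to $\Lambda\le5$ beside each propagator in \eqref{eq:factor}. By Lemma \ref{lem:speed}(c) we may then replace $X$ by $E_a\oplus C_a$, and commute the cutoffs out again. All errors are negligible.

The propagator and $\chi_*$ are now tensor products. So it is enough to show that, on $C_a$,
\[
\one_{B_+}U(\tau)g(|x|)U(\tau)\one_{B_-},\qquad g=\phi(\cdot/r),
\]
is negligible, where $B_\pm$ are balls of negligible radius about $\pm\tau\xi_\pm^\perp$. Replace $h$ by $\tau h$ and use \eqref{eq:tip}. By Lemma \ref{lem:speed}(b), $U(-2)g(\Lambda)$ moves supports by at most $5r$, up to a negligible error. Thus the norm is at most $\|a_+Sa_-\|$ plus a negligible term, for caps about
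\[
y_\pm=\pm\xi_\pm^\perp/|\xi_\pm^\perp|.
\]
The caps have negligible radius because $\tau|\xi^\perp_\pm|\neq0$ in $\KK$. Since the collision is not geometric, Proposition \ref{prop:cone} shows that $a_+Sa_-$ is negligible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
We use induction on $m$. The plan is to realize $S$ as propagation along rays that miss the vertex, with a new Planck constant.

\emph{Step 1: the Planck constant.} Enlarge $a_\pm$ to smooth cutoffs at a scale $\delta$ that is a fixed positive power of $\ep$. Take a dyadic partition $1=\sum_{k\ge0}\Theta_k$, where $\Theta_k=\beta(2^{-k}\sqrt{\Delta_Y})$ for $k\ge1$ and $\supp\beta\subset[1/2,2]$. Put $A_k=a_+S\Theta_ka_-$.

If $\tilde\Theta_k$ are slightly wider cutoffs, Lemma \ref{lem:speed}(a) gives $A_k=\tilde\Theta_kA_k\tilde\Theta_k+O(2^{-k}/\delta)$. By almost orthogonality, the sum over $2^k\ge\delta^{-2}$ has norm at most $C\sup_k\|A_k\|+C\delta$. Only $O(\log(1/\ep))$ terms remain. Hence some $A_k$ is not negligible.

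By the H\"older and Sobolev inequalities, $\|a_-u\|\le C\delta^c\|u\|_{H^1(Y)}$ for some $c>0$. Thus $\|A_k\|\le C\delta^c2^k$, and therefore
\[
h=2^{-k}
\]
is negligible. We use this $h$ from now on, and write $\Theta=\Theta_k$. The operator $\Theta$ commutes with $\Lambda$, $|x|$ and $\cF$.

\emph{Step 2: passage to the cone.} Let $\eta=\max(\delta,h^{\kappa/2})$, with $\kappa$ small depending only on $C$. Choose $\varphi$ supported in $\supp a_-$, with $\|\varphi\|\le1$, such that $a_+S\Theta\varphi$ is not negligible. Let $F=g(r)\varphi(y)$, where $g$ is a normalized bump of width $\eta$ at $r=1$. Take cutoffs $\chi_\pm$ and $f$ at scale $\eta$, equal to $1$ on $\supp g\times\supp a_\pm$ and on $\supp g$ respectively. We claim that
\[
G=\psi(\Lambda)\chi_+\,\cF f(\Lambda)\Theta\cF\,\chi_-\psi(\Lambda)
\]
is not negligible.

By \eqref{eq:hankel} and Lemma \ref{lem:speed}(a), $G$ differs negligibly from
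\[
\chi_+S\psi(\Lambda)f(|x|)\psi(\Lambda)\Theta\chi_-.
\]
Now $(P-h^2\Delta_Y)\Theta F=O(\eta+h^2\eta^{-2})$. Since $P$ and $\Delta_Y$ commute, $(1-\psi(\Lambda))\Theta F$ is negligible. So $GF$ differs negligibly from $\chi_+S\Theta F$, which proves the claim.

\emph{Step 3: the contributing rays.} Choose a moderate $L\ge10$ such that, over $\KK$, the ball $B(y_\pm,10/L)$ meets only facets containing $y_\pm$. Set
\[
(t_1,t_2,t_3,t_4)=(-2L,-L,L,2L).
\]
Take a partition of unity made of bumps at scale $\eta$ and one function supported outside $B(0,10L)$. For a quadruple $\chi=(\chi_1,\dots,\chi_4)$ of its members put
\begin{gather*}
H(\chi)=\chi_4[t_4]\chi_3[t_3]\,f(\Lambda)\Theta\,\chi_2[t_2]\chi_1[t_1],\\
G(\chi)=\psi(\Lambda)\chi_+\cF H(\chi)\cF\chi_-\psi(\Lambda),
\end{gather*}
so that $G=\sum G(\chi)$. Call $\chi$ \emph{relevant} if $\|G(\chi)\|\ge h^{1/4}$. The norms of the other terms add up to at most $\eta^{-5m}h^{1/4}$, which is negligible.

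Let $\chi$ be relevant. We apply Theorem \ref{theo:propagation} to three parts of $G(\chi)$. Each time we first dilate $x$, $t$ and $h$ by a common moderate factor, to make the total time equal to $1$.

By \eqref{eq:lens}, the part $\chi_2[t_2]\chi_1[t_1]\cF\chi_-$ is, up to a unitary factor on the left, a product \eqref{eq:W} with times $0,1/(2L),1/L$ and cutoffs $\chi_-$, $\chi_1(2L\,\cdot)$, $\chi_2(L\,\cdot)$. So $\chi_1,\chi_2$ are bumps. If $x_1,x_2$ are their centers, a ray over $\KK$ of speed at most $4$ passes through $y_-$, $x_1/(2L)$, $x_2/L$ at these times. It starts at $y_-$ and stays where $C$ is a cone with vertex $y_-$. Hence it is a straight line $y_-+sv$, and
\[
x_k=v-t_ky_-,\qquad k=1,2.
\]
For $t\le t_2$ the point $b=v-ty_-$ is a positive multiple of a point on that ray. Thus $b\in C\setminus\{0\}$ and $y_-\in E_b$, so this half-line has no collisions.

Taking adjoints and complex conjugates, we find in the same way that $x_k=v'+t_ky_+$ for $k=3,4$, and that the half-line $v'+ty_+$, $t\ge t_3$, has no collisions.

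Finally, in $H(\chi)$ we may commute $f(\Lambda)\Theta$ to the right, with error $O(h^{1/2})$. So a ray over $\KK$ of speed $1$ passes through $x_1,\dots,x_4$. Any such ray is straight on $[t_1,t_2]$ and on $[t_3,t_4]$, because $|x_2-x_1|=|x_4-x_3|=L$. It therefore extends to a ray with
\begin{equation}\label{eq:type}
\begin{gathered}
\text{initial velocity $-y_-$, final velocity $y_+$,}\\
\text{and all collisions in $(t_2,t_3)$.}
\end{gathered}
\end{equation}

\emph{Step 4: orthogonality.} Let $N_0$ bound the number of itineraries in $C$. By Lemma \ref{lem:unique}(b), any $N_0+1$ relevant quadruples include two for which the four distances $|x_k-x_k'|$ differ negligibly. Taking the worst choice for each $j$, we find a negligible $r\ge\eta$ such that they always include two for which these distances differ by at most $r$.

Group the bumps according to the cube of side $r$ that contains their center. This gives a coarser partition of unity. Retain those quadruples from it that contain a relevant one. A given cube occurs in the first place of a bounded number of retained quadruples. Otherwise there would be $N_0+1$ relevant quadruples with $x_1$ in that cube and with mutual distances larger than $Cr$. The same holds for the last place.

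The retained operators $U(t_4)H(\chi)U(-t_1)$ therefore have boundedly overlapping supports on both sides. The norm of their sum is at most $C\max\|H(\chi)\|$. Since $G$ is not negligible, some retained $H(\chi)$ is not negligible.

\emph{Step 5: induction.} For this $\chi$, commute $f(\Lambda)\Theta$ to the right and apply Lemma \ref{lem:split} with $I\supset\supp f$ of length $O(\eta)$. By Step 3, every ray in $\Gamma$ extends as in \eqref{eq:type}. For one of them, $W_\gamma f(\Lambda)\Theta$ is not negligible.

This ray misses the vertex. Indeed, on the range of $\Theta$,
\[
\||x|^{-1}u\|\le2\||x|^{-1}h\sqrt{\Delta_Y}\,u\|\le2\|\Lambda u\|.
\]
If $\gamma$ met the vertex, then $\chi_*f(\Lambda)\Theta$ would be negligible for the corresponding factor $\chi_*$. Commuting $f(\Lambda)\Theta$ up to that factor would show that $W_\gamma f(\Lambda)\Theta$ is negligible.

All collisions of $\gamma$ thus have codimension less than $m$. Those of codimension one are geometric by definition. The others are geometric by Lemma \ref{lem:collision} and the induction hypothesis.
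\end{proof}

\subsection{Resonance widths}\label{sub:widths}
We return to the exterior of a non-trapping obstacle. Fix $R$ with $\cO\subset B(0,R)$. A ray that leaves a ball containing $B(0,R)$ never returns to it. So there is $T>0$ such that no geometric ray on $[0,T]$ with speed in $[1/4,4]$ has both endpoints in $\overline{B(0,R+1)}$. The same is then true over $\KK$.

\begin{lemma}\label{lem:gain}
There is $\alpha>0$ such that, for $h\le\ep\le\alpha$ and $|x_0|,|x_1|\le R+1$,
\[
\|\one_{B(x_1,\ep)}U(T)\psi(\Lambda)\one_{B(x_0,\ep)}\|\le\ep^\alpha.
\]
\end{lemma}

\begin{proof}
Otherwise there are sequences, with $\ep\to0$ and $h\le\ep$, for which the operator is not negligible in the sense of Section \ref{sub:K}. Enlarge the indicator functions to Lipschitz cutoffs $\chi_0,\chi_1$ at the negligible scale $\max(\ep,h^\kappa)$. By Lemma \ref{lem:speed}(a), $\chi_1U(T)\chi_0\one_{[1/4,4]}(\Lambda)$ is not negligible. By Lemmas \ref{lem:split} and \ref{lem:collision}, a geometric ray over $\KK$ joins $x_0$ to $x_1$. This contradicts the choice of $T$.
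\end{proof}

\begin{prop}\label{prop:decay}
Let $\chi\in C_c^\infty(B(0,R);[0,1])$ and $\Pi=\one_{[1/2,2]}(\Lambda)$. There exist $T_1,c>0$ such that $\|\chi U(T_1)\chi\Pi\|\le h^c$ for small $h$.
\end{prop}

\begin{proof}
Fix an integer $N$ with $N\alpha>2n$, and let $T_1=NT$. Let $\ep=h^\beta$ with $\beta>0$ small. Take a partition of unity made of $O(\ep^{-n})$ bumps supported in balls of radius $\ep$, and one function supported outside $B(0,R+1/2)$. Insert it at the times $0,T,\dots,NT$. This writes $\chi U(T_1)\chi\Pi$ as a sum of $O(\ep^{-n(N+1)})$ terms.

Let $Z$ be the set of tuples $(\gamma(0),\gamma(T),\dots,\gamma(NT))$, where $\gamma$ is a ray with speed in $[1/4,4]$ and endpoints in $\overline{B(0,R+1/4)}$. By Theorem \ref{theo:propagation}, a term of norm at least $h^{1/2}$ involves only bumps, and their centers form a tuple within $O(\ep)$ of $Z$.

The set $Z$ is bounded and semialgebraic. By Lemmas \ref{lem:rays} and \ref{lem:unique}(a), its projection to the first and last entries has finite fibers. Hence $\dim Z\le2n$, and $Z$ is covered by $O(\ep^{-2n})$ balls of radius $\ep$ \cite[Chapter 5]{YC}. So there are only $O(\ep^{-2n})$ such terms.

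In each of them insert $\psi(\Lambda)$ beside every propagator, with error $O(h/\ep)$, and apply Lemma \ref{lem:gain} $N$ times. Altogether,
\[
\|\chi U(T_1)\chi\Pi\|\le C\ep^{N\alpha-2n}+C\ep^{-n(N+1)}h^{1/2}.
\]
For small $\beta$, both terms are bounded by positive powers of $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $\cO\cup\supp\chi\subset B(0,R_0)$, and write $B_k=B(0,R_0+k)$. Let $\lambda$ be a point of \eqref{eq:region} that is not a pole, with $\nu_0\le1$. Let $u=R(\lambda)f$, with $f$ supported in $B_0$. Put $h=1/\Re\lambda$ and $z=h^2\lambda^2$, so that $(P-z)u=h^2f$. Choose cutoffs
\[
\theta\in C_c^\infty(B_1),\qquad\chi_0\in C_c^\infty(B_3),\qquad\chi_1\in C_c^\infty(B_5),
\]
equal to $1$ near $\overline{B_0}$, $\overline{B_2}$ and $\overline{B_4}$ respectively. Write $A=\|\chi_0u\|$.

We first record the standard properties of $u$ away from the obstacle. By analytic continuation, $(1-\theta)u$ is the free resolvent applied to $-[\Delta,\theta]u$. By interior elliptic estimates, $\|[\Delta,\theta]u\|\le Ch^{-1}A$. For $x\in B_6\setminus B_2$ and $y\in B_1$, the free kernel is
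\[
\lambda^{(n-3)/2}e^{i\lambda|x-y|}b(\lambda,x,y),
\]
where $b$ is bounded together with its derivatives in $x,y$. The mixed Hessian of $|x-y|$ has rank $n-1$. H\"ormander's $L^2$ estimate for oscillatory integrals \cite[Chapter IX]{St} therefore bounds this kernel in norm by $Che^{C|\Im\lambda|}$. For $v=\chi_1u$ and $w=[P,\chi_1]u$ we obtain
\begin{equation}\label{eq:outside}
\|v\|+h^{-1}\|w\|\le Ce^{C|\Im\lambda|}A.
\end{equation}

The same formula shows that, up to $O(h^\infty)A$, the function $w$ is microlocalized in $\{|x|\ge R_0+4,\ |\xi|=1,\ x\cdot\xi>0\}$. Its free evolution stays away from $\overline{B_3}$ in forward time, and so approximates its evolution on $X$. Hence
\begin{equation}\label{eq:outgoing}
\|\chi_0U(t)w\|=O(h^\infty)A\qquad\text{for bounded }t\ge0.
\end{equation}

Now $(P-z)v=h^2f+w$, and Duhamel's formula reads
\[
v=e^{iT_1z/2h}U(T_1)v+\frac{i}{2h}\int_0^{T_1}e^{itz/2h}U(t)(h^2f+w)\,dt.
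\]
Here $|e^{itz/2h}|=e^{t|\Im\lambda|}$. Take $T_1$ and $c\le1$ from Proposition \ref{prop:decay}, for a cutoff equal to $1$ on $B_5$. Since $z$ is close to $1$, we have $\|(1-\Pi)v\|\le C\|h^2f+w\|$. Multiplying Duhamel's formula by $\chi_0$ and using \eqref{eq:outside} and \eqref{eq:outgoing} gives
\[
A\le Ce^{C_1|\Im\lambda|}\big(h\|f\|+h^cA\big),
\]
with $C_1$ independent of $\nu_0$.

In \eqref{eq:region} we have $e^{C_1|\Im\lambda|}\le h^{-C_1\nu_0}$. If $\nu_0<c/C_1$ and $\lambda_0$ is large, the last term can be absorbed. This proves \eqref{eq:bound} away from the poles, for every cutoff supported in $B_0$. By meromorphy there are no poles in the region.
\end{proof}

\subsection{Quantum evolution}
A logarithmic region gives in turn a loss proportional to the elapsed time, as in \cite{GW} and \cite[Theorem 7.15]{DZ}. We need this for Theorem \ref{theo:converse}.

\begin{prop}\label{prop:evolution}
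Suppose that $\chi R(\lambda)\chi$ is holomorphic and polynomially bounded in \eqref{eq:region}. There is $C$ such that, for each fixed $t>0$,
\[
\|\chi U(t)\psi(\Lambda)\chi\|=O(h^{\nu_0t/8-C}).
\]
\end{prop}

\begin{proof}
Let $R^-(\lambda)=(\Delta-\lambda^2)^{-1}$ for $\Im\lambda<0$. By Stone's formula the operator equals
\[
\frac1{\pi i}\int_0^\infty e^{-ith\lambda^2/2}\psi(h\lambda)\,\chi\big(R(\lambda)-R^-(\lambda-i0)\big)\chi\,\lambda\,d\lambda.
\]
Replace $\psi$ by an almost analytic extension supported over $(1/4,4)$, and move the contour to $\Im\lambda=-\frac12\nu_0\log(1/h)$. The area term is $O(h^\infty)$, because $R^-(\lambda)=O(1/|\Im\lambda|)$. On the new contour the exponential is at most $h^{\nu_0t/8}$.
\end{proof}

\section{Necessity of the hypothesis in two dimensions}\label{sec:plane}

\subsection{Wave packets}
Let $n=2$. Glue two copies of $\RR^2\setminus\cO$ along the sides of $\cO$, and complete the result to an oriented flat surface $\widetilde X$ with finitely many cone points. The Dirichlet and Neumann Laplacians are the odd and even parts of the Friedrichs Laplacian on $\widetilde X$, as in \cite{BW}.

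A geodesic arriving at a cone point has two \emph{geometric continuations}. They are the limits of parallel geodesics passing on its left and on its right, and they may coincide. By unfolding the auxiliary ray in Definition \ref{defi:rays}, we see that each geometric ray lifts to a geodesic that continues geometrically at every cone point.

Let $K_t=e^{it\partial_y^2/2}$ on $L^2(\RR)$, and let $g(z)=e^{-z^2}$. For a unit vector $q$ at a regular point of $\widetilde X$, take oriented Euclidean coordinates $(z,y)$ centered there, with $q=\partial_z$. Define the packet with \emph{profile} $f\in L^2(\RR)$ by
\[
u(q,f,t)=h^{-1/2}e^{i(z+t/2)/h}\,\theta(z,y)\,(K_tg)(z/\sqrt h)\,f(y/\sqrt h),
\]
where $\theta$ is a cutoff equal to $1$ near the origin. Packets with different $q$ are asymptotically orthogonal as $h\to0$.

\begin{lemma}\label{lem:packet}
As long as the geodesic $q_s$ from $q$ has met no cone point,
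\[
U(s)u(q,f,t)=u(q_s,K_sf,t+s)+o(1)_{L^2}.
\]
Suppose that it first meets one at time $s_0$, and let $q_s^\pm$ be the continuations passing on the side $\pm y>0$. For $s>s_0$, until another cone point is met,
\[
U(s)u(q,f,t)=\sum_\pm u\big(q_s^\pm,K_{s-s_0}\one_{\pm y>0}K_{s_0}f,t+s\big)+o(1)_{L^2}.
\]
\end{lemma}

\begin{proof}
By density and unitarity we may take $f$ to be a Schwartz function. For the second assertion we may even take $K_{s_0}f\in C_c^\infty(\RR\setminus\{0\})$.

In the plane and without $\theta$, the first formula is exact. Cutting the packet off to a disc of radius $h^{1/3}$ produces an error $O(h^\infty)$ in the equation. By Duhamel's formula this proves the first assertion. It also describes the incoming and outgoing packets for $|s-s_0|\ge h^{1/4}$.

For $|s-s_0|\le h^{1/4}$, keep both profiles fixed at their values at $s_0$ and translate the packet rigidly. Its two halves stay in the open half-planes $\pm y>0$. Each half-plane maps by a local isometry into the cone minus its tip, with a bounded number of sheets. Pushing the halves forward gives a solution of $(hD_s+P/2)u=O(h)_{L^2}$. The accumulated error is $O(h^{1/4})$. At the ends of the interval this solution matches the stated packets up to $o(1)$.
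\end{proof}

\subsection{Survival of the packet}
We must show that the repeated cuts, and interference between different branches, never extinguish a packet.

Let $\Sigma=\{re^{i\vartheta}:r\ge0,\ 0\le\vartheta\le\pi/4\}$. Let $\mathcal A$ be the space of entire functions that are in $L^2(\RR)$ and are polynomially bounded on $\Sigma\cup-\Sigma$.

\begin{lemma}\label{lem:analytic}
If $f\in\mathcal A$ and $t>0$, then $K_t\one_{\pm y>0}f\in\mathcal A$.
\end{lemma}

\begin{proof}
By symmetry take the plus sign. Insert a factor $e^{-\delta w^2}$, rotate the contour, and let $\delta\to0$. This gives
\[
(K_t\one_{y>0}f)(y)=(2\pi it)^{-1/2}\int_0^{e^{i\pi/4}\infty}e^{i(w-y)^2/2t}f(w)\,dw,
\]
which is entire in $y$. For $y\in-\Sigma$ the exponential is bounded by $e^{-|w|^2/2t}$, so the integral is bounded. For $y\in\Sigma$, deform the contour to the segment $[0,y]$ followed by $y+e^{i\pi/4}[0,\infty)$. The exponential is at most $1$ on the first part and is a Gaussian on the second. This gives a polynomial bound.
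\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:converse}]
Suppose that some ball contains arbitrarily long geometric rays, and let $\chi=1$ near its closure. By Proposition \ref{prop:evolution} there is $T_0$ such that
\begin{equation}\label{eq:tozero}
\|\chi U(t)\psi(\Lambda)\chi\|\to0\qquad\text{for each }t>T_0.
\end{equation}
Lift to $\widetilde X$ a unit speed geometric ray $\gamma$ in the ball, of length greater than $T_0$, which starts at a regular point with velocity $q$.

Let $u_0$ be the odd or even part, according to the boundary condition, of $u(q,f,0)$ with $f(y)=(1+y)e^{-y^2}$. It consists of one or two packets with profiles in $\mathcal A$. The profile at $q$ is nonzero even if $\gamma$ starts along a side, since $f$ is neither even nor odd. Also $\psi(\Lambda)\chi u_0=u_0+o(1)$.

By Lemma \ref{lem:packet}, apart from finitely many times in any bounded interval, $U(t)u_0$ is a finite sum of packets plus $o(1)$. Merge packets with the same position and direction. The resulting profiles do not depend on $h$, and by Lemma \ref{lem:analytic} they lie in $\mathcal A$.

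We claim that the profile travelling along $\gamma$ never vanishes identically. Between cone points it evolves unitarily. When it reaches a cone point it is entire, so if it is nonzero, then both its halves are nonzero. Suppose that $\gamma$ continues on the side $y>0$. Exactly one incoming direction has this outgoing direction as its continuation on that side. So the new profile agrees on $y>0$ with the old one, and is nonzero. The case $y<0$ is the same, and the claim follows.

By asymptotic orthogonality, $\liminf_{h\to0}\|\chi U(t)u_0\|>0$ for some $t>T_0$. This contradicts \eqref{eq:tozero}.
\end{proof}

\appendix

\section{Proof of Theorem \ref{theo:propagation}}\label{app}

Suppose that the theorem is false. Then there are counterexamples with $\kappa=\kappa_j\to0$ and $h^\kappa\to0$. Use the conventions of Section \ref{sub:K} with $\ep=h^{\sqrt\kappa}$. Then $h^\kappa$ is not negligible, while $h\le\ep^C$ for every $C$.

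Call an operator \emph{small} if its norm is at most $h\ep^{-C}$ for some $C$. Call it \emph{large} if its norm is at least $h^{1/2}\ep^C$ for some $C$. A large operator is not small. If it is the sum of a small operator and at most $\ep^{-C}$ other terms, then one of those terms is large.

\emph{Construction of a path.} Subdividing $I$, we find $\sigma\in I$ such that $W\Pi$ is large, where now $\Pi=\one_{[\sigma-\ep,\sigma+\ep]}(\Lambda)$. Let $f$ be a smooth cutoff at scale $\ep$ with $f(\Lambda)\Pi=\Pi$. By Lemma \ref{lem:speed}(a), $f(\Lambda)$ can be inserted anywhere in the products below, with a small error.

A \emph{history} is a product $W'$ of the form \eqref{eq:W}, with finitely many times $s_k$, such that $W'\Pi$ is large. We require its cutoffs to be bounded by $1$, to have Lipschitz constants $O(1/\ep)$, and to be supported in balls $B(x_k,\ep)$ with $x_k\in X$.

Insert a partition of unity at scale $\ep$ at each $t_k$. By Lemma \ref{lem:speed}(b), all but $\ep^{-C}$ of the bumps can be discarded together, with a small error. We obtain a history with times $t_k$ and with $\dist(x_k,\supp\chi_k)\le\ep$. In the same way, any history can be extended to include one more time in $[0,T]$, keeping its existing points.

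We repeat this countably many times. At each stage, adjoin the coordinates of the new point to a countable real closed subfield of $\KK$, which initially contains $\sigma$, the classes $t_k,x_k$ and the coefficients of $X$. Enumerate the new times so that each element of these subfields lying in $[0,T]$ is eventually used. The union is a real closed field $\FF\subset\KK$, and we obtain a map
\[
x:[0,T]\cap\FF\to X(\FF),\qquad x(t_k)=x_k.
\]
Any finitely many of its values belong to one history. Lemma \ref{lem:speed}(b), applied to consecutive factors, shows that $x$ is well defined and satisfies (L).

We verify (Q) below. Lemma \ref{lem:rays} then shows that $x$ is a ray over $\FF$. By \eqref{eq:transfer}, the tuple $(\sigma,t_0,\dots,t_N,x_0,\dots,x_N)$ is negligibly close to the set \eqref{eq:R}. Since $h^\kappa$ is not negligible, some real ray satisfies \eqref{eq:near}. This is the desired contradiction.

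\emph{Verification of \textup{(Q)}.} Let $J$ and $a$ be as in (Q). Take a history containing the endpoints of $J$ and a given interior time, and keep only its factors belonging to $J$. Choose the representative of $a$ exactly on the hyperplanes in question, and translate it to $0$.

Enlarge $\cE_J$ by a non-negligible amount to a convex open set that meets no further facets. Within this set, each chamber cut out by those hyperplanes lies either inside or outside $X$. So $X$ agrees there with a polyhedral cone with vertex $0$. By Lemma \ref{lem:speed}(a),(c) we may transfer the product to this cone. Widening the interval in $\Pi$ by a constant factor, we obtain on the cone a large operator
\[
W\Pi=\chi_lU(s_l-s_{l-1})\cdots U(s_1-s_0)\chi_0\Pi.
\]
Let $c_k$ be the coefficients of the second divided difference at the three chosen times, with $c_k=0$ at the other times. They are moderate. We must show that
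\[
\delta=\sum_kc_k|x_k|^2-\sigma^2
\]
is negligible.

Put $q_t(u,v)=\langle(x+thD)u,(x+thD)v\rangle$. Polarizing \eqref{eq:virial} gives
\[
q_t(U(s)u,U(s)v)=q_{t+s}(u,v).
\]
Let $u=\Pi u'$ and $v=\theta\psi(\Lambda/2)v'$ or, more generally, $v=\theta\tilde\psi(\Lambda)v'$, where $u',v'$ are unit vectors. We take for $\tilde\psi$ a fixed cutoff equal to $1$ on $[0,5]$, and for $\theta$ a cutoff at unit scale equal to $1$ on $B(x_l,1)$. Let $u_k$ be the result of applying to $u$ the factors of $W$ up to and including $\chi_k$. Let $v_k$ be the result of applying to $v$ the adjoint of the remaining factors. By \eqref{eq:virial} and conservation of energy, applying $x$ or $hD$ to any of these vectors gives a moderate norm.

Consider the quadratic polynomials $Q_k(t)=q_{t-s_k}(u_k,v_k)$. With $w=U(s_{k+1}-s_k)u_k$,
\[
Q_{k+1}(t)-Q_k(t)=q_{t-s_{k+1}}(\chi_{k+1}w,v_{k+1})-q_{t-s_{k+1}}(w,\chi_{k+1}v_{k+1}).
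\]
Each term that does not cancel contains $hD\chi_{k+1}$, so this difference is small for $t\in[0,T]$. For the same reason, the leading coefficient $\langle hDu_0,hDv_0\rangle$ of $Q_0$ equals $\langle WPu,v\rangle$ up to a small error. On the other hand,
\[
Q_k(s_k)=\langle(|x_k|^2W+W^{(k)})u,v\rangle,
\]
where $W^{(k)}$ is $W$ with $\chi_k$ replaced by $(|x|^2-|x_k|^2)\chi_k$. Take the divided difference of $Q_0$, and remove $\tilde\psi(\Lambda)$ by Lemma \ref{lem:speed}(a). We obtain
\begin{equation}\label{eq:absorb}
\delta\,W\Pi=W(P-\sigma^2)\Pi-\sum_kc_kW^{(k)}\Pi+\text{small}.
\end{equation}

Identity \eqref{eq:absorb} holds uniformly over all choices of cutoffs supported in the same balls and satisfying $\|\chi_k\|_\infty+\ep\Lip\chi_k\le1$. Let $\mu$ be the supremum of $\|W\Pi\|$ over these choices, so that $\mu\ge h^{1/2}\ep^C$. Multiplication by $|x|^2-|x_k|^2$ reduces this norm of $\chi_k$ by a negligible factor, and $(P-\sigma^2)\Pi=O(\ep)$. Thus \eqref{eq:absorb} gives
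\[
|\delta|\mu\le\ep^{1/2}\mu+h\ep^{-C}.
\]
Dividing by $\mu$ shows that $\delta$ is negligible. This proves (Q) and the theorem.\qed

\end{document}
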